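\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,url}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\frA}{\mathfrak A}
\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}
\newcommand{\bI}{\mathbf I}
\newcommand{\one}{\mathbf 1}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\DHR}{DHR}
\def\<{\langle}
\def\>{\rangle}

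\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Every unitary braided tensor category is the DHR category\\ of a Haag dual two-dimensional net}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cB$ be a unitary braided tensor category with at most countably many simple objects.
We construct a Poincar\'e covariant local net $\cA_\cB$ on the two-dimensional Minkowski space
whose positive-energy DHR representations with finite statistics form a braided category equivalent to $\cB$.
Every positive-energy DHR representation is a direct sum of these and can be localized in any double cone.
The net has a unique vacuum and a mass gap, and it satisfies the Bisognano--Wichmann property and Haag duality for all double cones.
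The vacuum is cyclic for the double cones above a fixed size.

In particular, every unitary modular tensor category is the superselection theory of a relativistic local net.
The net is obtained from an infinite braided product of integrable kink models, and it is not conformal.
\end{abstract}

\section{Introduction}
In the Haag--Kastler framework, the charges of a quantum field theory are encoded in the
Doplicher--Haag--Roberts (DHR) category of its net of observables \cite{DHR}.
In four spacetime dimensions this category is symmetric and is the dual of a compact group \cite{DR90},
and Doplicher and Piacitelli proved that every compact metrizable group occurs \cite{DP02}.
In two dimensions the category is only braided \cite{FRS89},
and the corresponding problem is to decide which braided categories occur.

This problem has mostly been studied for conformal nets. There it takes the form of the question of V.~Jones whether all
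subfactors come from conformal field theory \cite{Jon17}, and of the conjecture that every unitary modular tensor category is the
representation category of a completely rational net \cite{Kaw18}, see also \cite{GR26}.
Realizations are known family by family: loop groups \cite{Was98}, lattices \cite{DX06},
twisted doubles of finite groups \cite{EG22}, doubles of subfactors with index less than $4$ \cite{Bis16},
and recently the center of the Haagerup category \cite{Hua26}.
General constructions exist for Drinfeld centers on spin chains \cite{Jon24,BJ26}, where there is no spacetime symmetry.
As far as we know, no general existence theorem has been available for relativistic nets, conformal or not.

In this work we solve the problem for Poincar\'e covariant nets.
To any unitary braided tensor category $\cB$ with at most countably many simple objects we associate a Haag dual local net $\cA_\cB$
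with a unique vacuum and a mass gap (Theorem \ref{th:net}).
We prove that its category of positive-energy DHR representations is exactly the completion of $\cB$ under direct sums,
as a braided category (Theorem \ref{th:classification}).
The category $\cB$ need not be finite, modular, or a Drinfeld center.

Let us state the limits of the result. The net is massive, so the conjecture on conformal nets is not settled.
There are infinitely many particle species of the same mass.
All double cones carry large algebras and all charges can be localized in any of them,
but we prove the Reeh--Schlieder property only above a minimal size, as in \cite{AL17}.

The construction has two steps. In the first one, we attach to a self-dual object $X$ of $\cB$ a factorizing S-matrix with values in the
Temperley--Lieb algebra of $X$. We build its wedge-local fields inside the category,
following Schroer, Buchholz and Lechner \cite{Sch97,BL04,Lec08,LS14}.
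Such S-matrices, periodic in the rapidity up to a sign, are known in physics \cite{LRS03};
see \cite{CCK24,BCL25} for kink scattering and integrable chains with categorical symmetry.
For non-diagonal S-matrices, the existence of local observables was reduced in \cite{AL17} to a conjectural intertwiner property.
We avoid that property by a Hilbert--Schmidt estimate, in which only one rapidity is continued at a time.

A single kink model cannot solve the problem, because its wedge algebras split at large distance.
Splitting is the mechanism behind M\"uger's theorem that Haag dual nets with the split property for wedges have no non-trivial DHR sector \cite{Mug98}.
In the second step we therefore take infinitely many kink models and twist their charged fields by the braiding of $\cB$,
so that left and right fields still commute.
A sequence of increasingly heavy factors makes the charges localizable in small regions.
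An infinite repetition of one and the same factor forces Haag duality.
Braided products appear in \cite{EW07,BKLR16}, and twisted products of wedge algebras with abelian charges in \cite{Tan14}.
The sectors are implemented by twisted charge-shifting unitaries whose exchange relation is matched with the braiding,
as in \cite{AGT25} for abelian charges.

The plan of the paper is the following.
Section \ref{sec:prelim} fixes the terminology on nets and categories.
Section \ref{sec:data} treats wedge algebras internal to a tensor category and derives local observables from a splitting property.
Section \ref{sec:kink} constructs the kink models and proves that they split.
Section \ref{sec:net} defines $\cA_\cB$ and proves Haag duality,
and Section \ref{sec:class} classifies its DHR representations.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local nets and DHR representations}
Let $W_R=\{x\in\bbR^{1+1}: x^1>|x^0|\}$ and $W_L=-W_R$. Their translates are called wedges.
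We write $x\le y$ if $y-x\in\overline{W_R}$.
For $y-x\in W_R$, the \textbf{double cone} $O=(x,y)$ is $(W_R+x)\cap(W_L+y)$.
Its \textbf{width} is the Lorentzian length of $y-x$, and its spacelike complement is $O'=(W_L+x)\cup(W_R+y)$.

A \textbf{local net} $(\cA,U,\Omega)$ consists of von Neumann algebras $\cA(O)$ on a Hilbert space, a continuous unitary representation $U$ of the
connected Poincar\'e group and a unit vector $\Omega$, with the following properties.
\begin{enumerate}[{(N}1{)}]
 \item \textbf{Isotony:} $\cA(O_1)\subset\cA(O_2)$ for $O_1\subset O_2$.
 \item \textbf{Locality:} $\cA(O_1)$ and $\cA(O_2)$ commute for $O_1\subset O_2'$.
 \item \textbf{Covariance:} $\Ad U(g)(\cA(O))=\cA(gO)$.
 \item \textbf{Positivity of energy:} the translations have spectrum in the closed forward cone.
 \item \textbf{Vacuum:} $\Omega$ is $U$-invariant, spans the space of translation invariant vectors,
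 and is cyclic for the $C^*$-algebra $\frA$ generated by all $\cA(O)$.
\end{enumerate}
For a region $S$, let $\frA(S)$ be the $C^*$-algebra generated by the $\cA(O)$ with $O\subset S$.
The net satisfies \textbf{Haag duality} if $\cA(O)=\frA(O')'$ for every double cone.
It has the \textbf{Bisognano--Wichmann property} if the modular group of $(\frA(W_R)'',\Omega)$ is given by the boosts.

A \textbf{positive-energy DHR representation} is a representation of $\frA$ on a separable Hilbert space
with two properties: its restriction to $\frA(O')$ is unitarily equivalent to the vacuum representation for some $O$,
and the translations are implemented by a continuous unitary representation satisfying (N4).
Under Haag duality, such a representation is equivalent to an endomorphism $\rho$ of $\frA$ which is localized in $O$
(that is, trivial on $\frA(O')$) and transportable to all translates of $O$.
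Localized transportable endomorphisms and their intertwiners form a tensor category under composition.
Its braiding is the unique natural family which equals $1$ on $(\rho,\rho')$ when $\rho$ is localized to the left of $\rho'$ \cite{DHR,FRS89}.
We denote by $\DHR(\cA)$ the full subcategory of the endomorphisms with positive energy.

\subsection{Tensor categories}
Throughout, $\cB$ is a \textbf{unitary braided tensor category}: a strict rigid $C^*$-tensor category with simple unit $\one$,
direct sums, subobjects and a unitary braiding $\ve$.
The letter $c$ runs over representatives of the simple objects, of which there are at most countably many.
We write $YZ$ for $Y\otimes Z$, so that $\ve(Y,Z):YZ\to ZY$.
We use standard solutions $R_c:\one\to\bar cc$, $\bar R_c:\one\to c\bar c$ of the conjugate equations \cite{LR97}.
They define the dimension $d$ and the spherical trace $\Tr_Z$, and we put $\tr_Z=d(Z)^{-1}\Tr_Z$.
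To \textbf{bend} a morphism means to apply Frobenius reciprocity with these solutions.

Let $\hB$ be the completion of $\cB$ under countable orthogonal direct sums \cite{NY16}. The tensor product and the braiding extend to it.
An object $G$ of $\hB$ is determined by the Hilbert spaces $G_c=\Hom(c,G)$,
and $\End(G)$ is the von Neumann algebra $\prod_c B(G_c)$.
Vectors, operator topologies and unbounded operators on $G$ refer to the Hilbert space $\bigoplus_c G_c$.
We disregard the zero object.

\section{Wedge data in a tensor category}\label{sec:data}
The braiding is not used in this Section or in the next one.

\subsection{Definition and first properties}
Let $F\in\hB$. A \textbf{left system} on $F$ is a family of $\sigma$-weakly closed subspaces
$\bL(Y,Y')\subset\Hom(YF,Y'F)$, $Y,Y'\in\cB$, which contains $\Hom(Y,Y')\otimes1_F$ and is closed under composition,
adjoints and the maps $t\mapsto 1_{Y''}\otimes t$.
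A \textbf{right system} $\bR(Z,Z')\subset\Hom(FZ,FZ')$ is defined symmetrically.
By bending, a system is determined by its spaces $\bL(c,\one)$ or $\bR(c,\one)$.
We say that $t:YF\to Y'F$ and $s:FZ\to FZ'$ \textbf{commute} if
\[
 (t\otimes1_{Z'})(1_Y\otimes s)=(1_{Y'}\otimes s)(t\otimes1_Z).
\]
In this sense, the commutant of a self-adjoint set of morphisms on one side is a system on the other side.
For $\Omega:\one\to F$ we abbreviate $t\Omega=t(1\otimes\Omega)$ and $s\Omega=s(\Omega\otimes1)$, and similarly for $\Omega^*$.

\begin{definition}
A \textbf{wedge datum} consists of an object $F\in\hB$, with components $\cH_c=\Hom(c,F)$, an isometry $\Omega\in\cH_\one$,
a continuous unitary representation $U$ of the Poincar\'e group in $\End(F)$, and commuting left and right systems $\bL,\bR$, such that:
\begin{enumerate}[{\rm(W}1{\rm)}]
 \item $U$ fixes $\Omega$. On the complement of $\Omega$ the energy is positive and the mass is at least $1$.
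 \item $\bL$ and $\bR$ are invariant under the boosts $e^{-i\tau P}$. Their translates $\bL_x,\bR_x$ satisfy
 $\bL_x\subset\bL_y$ and $\bR_y\subset\bR_x$ for $x\le y$.
 \item $\bL(c,\one)\Omega$ and $\bR(c,\one)\Omega$ are dense in $\cH_c$ for all $c$.
 \item For every $Z\in\cB$, the state $\tr_Z(\Omega^*\,\cdot\,\Omega)$ on $\bR(Z,Z)$ has the modular operator $e^{2\pi P}$ on its GNS space $\Hom(Z,FZ)$.
\end{enumerate}
The datum is \textbf{full} if all $\cH_c$ are infinite-dimensional.
\end{definition}

We put $\cL_x=\bL_x(\one,\one)$ and $\cR_x=\bR_x(\one,\one)$. These are von Neumann subalgebras of $\End(F)$.
By (W3), $\Omega$ is separating: if $s$ commutes with $\bL_x$ and $s\Omega=0$, then $s=0$, and symmetrically.
By (W1), the boosts have no eigenvector orthogonal to $\Omega$, because they shift the rapidity of the total momentum.

\begin{proposition}\label{pr:full}
For a full wedge datum the following hold.
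\begin{enumerate}[\rm(1)]
 \item $\cL_x$ and $\cR_x$ are type III factors. They act faithfully on $\cH_\one$, where they are each other's commutants.
 \item For $Y\in\cB$, both $\bL_x(Y,\one)$ and $\bR_x(Y,\one)$ contain a unitary. The systems $\bL_x,\bR_x$ are each other's commutants.
 \item $\cL_x\vee\cR_x=\bigvee_y\cL_y=\bigvee_y\cR_y=\End(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may take $x=0$.

(1) Faithfulness holds because $\Omega$ is separating. The modular group of $\cR_0\neq\bbC$ is ergodic, so $\cR_0$ is a type III$_1$ factor \cite{Lon79}.
On $\cH_\one$, the subalgebra $\cL_0\subset\cR_0'$ is invariant under the modular group and has $\Omega$ as a cyclic vector.
Hence it equals $\cR_0'$ \cite{Tak72}.

(2) Let $z\in\bR(Y,Y)$ be the projection onto the common kernel of $\bR(Y,\one)$.
By (W2) we have $(1-z)U(-y)z=0$ for $y=\tau(\pm1,1)$, $\tau\ge0$.
The generators of these translations are semibounded, so the equality extends to all real $\tau$ by analyticity.
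Thus $z$ commutes with the translations, and $z\Omega=\Omega\otimes z_0$ with $z_0\in\End(Y)$.
Now (W3) gives $\Hom(Y,F)z_0=0$, so $z_0=0$ by fullness, and $z=0$.
Therefore the corner $\cR_0$ of $\bR(\one\oplus Y,\one\oplus Y)$ has central support $1$.
This algebra is then a type III factor on a separable space, and the projections onto $\one$ and $Y$ are equivalent in it.
The same argument applies to $\bL$.

Let $s$ commute with $\bL$. After multiplying it by such unitaries we may assume $s\in\End(F)$.
By (1) it agrees with an element of $\cR_0$ on $\cH_\one$, hence everywhere, as $\Omega$ is separating. The other side is symmetric.

(3) Let $\bI\subset\bR$ be a boost invariant right system with $\bI(\one,\one)=\bbC$. We claim that $\bI(c,\one)=0$ for $c\neq\one$.
This space has the scalar product $ss'^*$. Bending $s$ to $\tilde s\in\bI(\one,\bar c)$ gives a second one, $\tilde s'^*\tilde s$.
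Let $s_1,\dots,s_k$ be orthonormal for the first and orthogonal for the second, with $a_i=\tilde s_i^*\tilde s_i$.
Taking partial traces in $\sum s_i^*s_i\le1$ and $\sum a_i^{-1}\tilde s_i\tilde s_i^*\le1$ gives
$\sum a_i\le d(c)$ and $\sum a_i^{-1}\le d(c)$, so $k\le d(c)$.
Thus $\bI(c,\one)\Omega$ is a finite-dimensional boost invariant subspace of $\cH_c$, and it vanishes.
By bending, $\bI(Z,Z')=1\otimes\Hom(Z,Z')$.

This applies to the system of those $s\in\bR$ with $s(T\otimes1)=(T\otimes1)s$ for all $T\in\cR_0$.
It also applies to $\bigcap_y\bR_y$. Indeed, for $T\in\bigcap_y\cR_y$ and $S\in\cL_0$, the function
$\<S^*\Omega,U(y)T\Omega\>=\<T^*\Omega,U(-y)S\Omega\>$ has its Fourier transform supported at $0$, so $T\in\bbC$.

Now $(F\bar c)_\one\cong\cH_c$ as $\End(F)$-modules.
By (1) and (2), an $\cL_y$-linear bounded map $(F\bar c)_\one\to(F\bar c')_\one$ is the restriction of a unique element of $\bR_y(\bar c,\bar c')$.
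The two cases above then show that the $\cH_c$ are irreducible and mutually inequivalent for $\cL_0\vee\cR_0$ and for $\bigvee_y\cL_y$.
The case of $\bigvee_y\cR_y$ is symmetric.
\end{proof}

\subsection{Splitting and local observables}
Let $O=(x,y)$. An \textbf{$O$-module} is an object $G\in\hB$ with normal maps from $\bL_x$ and $\bR_y$ into commuting left and right systems on $G$.
The maps must be linear, preserve the operations of a system, and send $f\otimes1_F$ to $f\otimes 1_G$ and $1_F\otimes f$ to $1_G\otimes f$.
We write $\End_O(G)$ for the von Neumann algebra of module endomorphisms.
The object $F$ is an $O$-module generated by $\Omega$.
The object $FF$ is an $O$-module generated by $\Omega\otimes\Omega$, with $\bL_x$ acting on the first factor and $\bR_y$ on the second.

\begin{definition}
A wedge datum is \textbf{split at $O$} if there is a unitary $O$-module map $V:FF\to F$.
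\end{definition}

By covariance and (W2), it is then split at every double cone of equal or larger width.
For a full datum we define
\[
 \cA(O)=\cA(x,y):=\End_O(F)=\cR_x\cap\cL_y\subset\End(F).
\]
The intersection is taken in $\End(F)$, not only on $\cH_\one$. These algebras satisfy (N1)--(N3).
The algebra $\frA$ they generate acts faithfully on $\cH_\one$, since each $\cA(O)$ does.

\begin{lemma}\label{lm:factor}
For a full wedge datum, $\End_O(FF)$ is a type III factor.
\end{lemma}
\begin{proof}
It contains $\cN=\cR_x\,\bar\otimes\,\cL_y$. A central element commutes with $\cN$ and with $\cL_x\otimes\cR_y$,
hence with $\Omega\Omega^*\otimes\Omega\Omega^*$ by Proposition \ref{pr:full}(3).
It acts as a scalar on the generator $\Omega\otimes\Omega$, so it is a scalar.
By Proposition \ref{pr:full}(1), compression to $\cH_\one\otimes\cH_\one\subset(FF)_\one$ is a normal conditional expectation onto the type III factor $\cN$.
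A semifinite factor admits no such expectation \cite{Tom59}.
\end{proof}

\begin{proposition}\label{pr:split}
Let a full wedge datum be split at a double cone $O_0=(x_0,y_0)$ of width $\ell$.
\begin{enumerate}[\rm(1)]
 \item $\frA(W_L+y)$ generates $\cL_y$, and $\frA(W_R+y)$ generates $\cR_y$. Hence $\frA''=\End(F)$.
 \item $\cA(O)\Omega$ is dense in $\cH_\one$ if the width of $O$ exceeds $2\ell$.
 \item Let $\pi$ be a representation of $\frA$ whose restriction to $\frA(W)$ extends normally to $\frA(W)''$ for every wedge $W$.
 Then $\pi$ extends normally to $\End(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $e_c$ be the projection of $(FF)_\one=\bigoplus_c\cH_c\otimes\cH_{\bar c}$ onto the $c$-th summand.
It is the restriction of an element of $\End(F)\otimes1$, and also of one of $1\otimes\End(F)$.
With unitaries $v\in\bR_{x_0}(\bar c,\one)$ and $u\in\bL_{y_0}(c,\one)$, put
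\[
 w_c=(1\otimes R_c^*\otimes1)(v^*\otimes u^*)\in\End_{O_0}(FF).
\]
It maps $\cH_\one\otimes\cH_\one$ onto $\cH_c\otimes\cH_{\bar c}$. Therefore:
\begin{itemize}
 \item[$(*)$] an operator on $(FF)_\one$ which commutes with all $e_c$ and $w_c$ is determined by its restriction to $\cH_\one\otimes\cH_\one$.
\end{itemize}
For $y\ge y_0$, let $\cN_y\subset V^*\cL_yV$ be generated by $\End(F)\otimes1$, $1\otimes\cL_y$ and the $w_c$.
By $(*)$, its commutant on $(FF)_\one$ is $1\otimes\cR_y=V^*\cR_yV$.
By Proposition \ref{pr:full}(1) it follows that $V\cN_yV^*=\cL_y$.

The algebra $\End(F)\otimes1$ is generated by the $\cR_x\otimes1$ with $x\le x_0$.
Moreover, $\cR_x\otimes1$, $1\otimes\cL_y$ and $w_c$ lie in $V^*\cA(x,y)V$.
This proves the first claim for $y\ge y_0$, hence for all $y$ by covariance. The second is symmetric.
Since $\End(F)\otimes1\subset V^*\cL_{y_0}V$, we also obtain
\begin{equation}\label{eq:step}
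 \cL_y=\cL_{y_0}\vee\cA(x_0,y),\qquad y\ge y_0 .
\end{equation}

(2) By covariance we may assume that all corners lie on the spatial axis. We label them by real numbers, with $O_0=(0,\ell)$.
Let $\cN$ be generated by the translates of $\cA(0,2\ell)$.
It contains $V(1\otimes\cL_y)V^*$ for $y=2\ell$.
If this holds for some $y\ge2\ell$, then it holds for $y+\ell$.
Indeed, $\cL_{y+\ell}=\cL_y\vee\cA(y-\ell,y+\ell)$ by a translate of \eqref{eq:step},
and $V(1\otimes T)V^*=T$ for $T\in\cA(y-\ell,y+\ell)\subset\cR_\ell$.
Thus $V^*\cN V$ contains $1\otimes\End(F)$, and likewise $\End(F)\otimes1$, as well as the $w_c$.
By $(*)$, $\cN$ is irreducible on $\cH_\one$. The Reeh--Schlieder argument gives the claim.

(3) Put $e=V(1\otimes\Omega\Omega^*)V^*\in\cR_{x_0}$, and define a normal map $E:\End(F)\to\cL_{y_0}$ by
\[
 E(T)=V(T_0\otimes1)V^*,\qquad T_0=(1\otimes\Omega)^*V^*TV(1\otimes\Omega).
\]
We have $eTe=eE(T)e$. If $T\in\cA(x,y)$ with $x\le x_0$, then $T_0\in\cR_x$ and $E(T)\in\cA(x,y_0)$.
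Denote by $\pi_L,\pi_R$ the normal extensions of $\pi$ to left and right wedge algebras.
For $\xi$ in the range of $\pi_R(e)$ and local $T$, we get
$\<\xi,\pi(T)\xi\>=\<\xi,\pi_L(E(T))\xi\>$, which is normal in $T$.
The vectors whose functionals extend normally to $\End(F)$ form a closed $\pi(\frA)$-invariant subspace.
It is invariant under $\pi_R(\cR_{x_0})$ and contains the range of $\pi_R(e)$.
As $e$ is a non-zero projection in the factor $\cR_{x_0}$, it is the whole space.
\end{proof}

\section{Kink models}\label{sec:kink}
We fix a mass $m\ge1$ and an object $X=Y\oplus\bar Y$ of $\cB$ with $\delta:=d(X)=2\cosh\eta$, $\eta>0$.
There is a standard solution $r:\one\to XX$ with $(r^*\otimes1)(1\otimes r)=1_X$ and $r^*r=\delta$.

\subsection{The S-matrix and the fields}
With $q=e^{-\eta}$, $\zeta=e^{2i\eta\theta/\pi}$ and $(w)_\infty=\prod_{k\ge0}(1-q^{4k}w)$, put
\[
 a(\theta)=-e^{i\eta\theta/\pi}\,\frac{(q^2/\zeta)_\infty\,(q^4\zeta)_\infty}{(q^4/\zeta)_\infty\,(q^2\zeta)_\infty},
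 \qquad S(\theta)=a(\theta)\,1+a(i\pi-\theta)\,rr^*\in\End(XX).
\]
The function $S$ is analytic for $-\pi<\operatorname{Im}\theta<2\pi$. It is periodic up to a sign, hence bounded on closed substrips.
Let $\sigma\ge1$ be the supremum of $\|S\|$ for $-\frac\pi2\le\operatorname{Im}\theta\le0$.
The product formula gives $a(\theta)a(-\theta)=1$ and
\[
 \frac{a(i\pi-\theta)}{a(\theta)}=\frac{q(1-\zeta)}{\zeta-q^2}=\frac{\sinh u}{\sinh(\eta-u)},\qquad u=-\frac{i\eta\theta}{\pi}.
\]
Thus $S$ is a scalar multiple of the Temperley--Lieb solution of the Yang--Baxter equation \cite{Bax82},
and $S(\theta)^*=S(-\theta)=S(\theta)^{-1}$ for real $\theta$.
The conjugate equation for $r$ gives the crossing relation
\begin{equation}\label{eq:crossing}
 (r^*\otimes1)(1\otimes S(i\pi-\theta))=(1\otimes r^*)(S(\theta)\otimes1).
\end{equation}

Let $S_j$ denote $S$ acting on the factors $j,j+1$ of $X^n$. The operators
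\[
 (D_j\Psi)(\theta_1,\dots,\theta_n)=S_j(\theta_{j+1}-\theta_j)\Psi(\dots,\theta_{j+1},\theta_j,\dots)
\]
define a unitary representation of the symmetric group on the object $L^2(\bbR^n)\otimes X^n$.
Let $\Pi_n$ be the average over the group, $F^{[n]}$ its range, $F=\bigoplus_{n\ge0}F^{[n]}$, and $\Omega$ the inclusion of $F^{[0]}=\one$.
The translation by $x$ is the multiplication by $\prod_j e^{im(x^0\cosh\theta_j-x^1\sinh\theta_j)}$.
The boosts are generated by $P=\sum_jp_j$, where $p_j=-i\partial/\partial\theta_j$. This gives (W1).

Note that $(e^{\lambda p}f)(\theta)=f(\theta-i\lambda)$.
We shall use the following consequence of the Paley--Wiener theorem, also along a fixed direction in $\bbR^n$.
If $g$ is bounded and analytic for $-\lambda\le\operatorname{Im}\theta\le0$, then multiplication by $g$ preserves $\Dom e^{\lambda p}$,
and $e^{\lambda p}g=g(\cdot-i\lambda)e^{\lambda p}$ there.

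For $f\in L^2(\bbR)$ we define $z^\dagger(f):XF^{[n]}\to F^{[n+1]}$ and $z(f):XF^{[n]}\to F^{[n-1]}$ by
\[
 z^\dagger(f)\Psi=\sqrt{n+1}\;\Pi_{n+1}(f\otimes\Psi),\qquad
 z(f)\Psi=\sqrt n\;(r^*\otimes1)\int f(\theta)\Psi(\theta,\cdot)\,d\theta .
\]
The operators $z'^\dagger(f),z'(f)$ on $F^{[n]}X$ are defined in the same way with the last variable.
For $f\in\Dom e^{-\pi p}$ and $g\in\Dom e^{\pi p}$, the left and right fields are
\[
 \phi(f)=z^\dagger(f)+z(e^{-\pi p}f),\qquad \phi'(g)=z'^\dagger(g)+z'(e^{\pi p}g).
\]
They act on vectors of finite particle number, and termwise on arbitrary sequences $(\Psi_n)$.
Their adjoints are bent fields:
\begin{equation}\label{eq:adjoint}
 \phi(f)^*=\bigl(1\otimes\phi(\overline{e^{-\pi p}f})\bigr)(r\otimes1),\qquad
 \phi'(g)^*=\bigl(\phi'(\overline{e^{\pi p}g})\otimes1\bigr)(1\otimes r).
\end{equation}

\begin{lemma}\label{lm:commute}
The fields $\phi(f)$ and $\phi'(g)$ commute.
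\end{lemma}
\begin{proof}
We argue as in \cite{LS14}. The two creation parts commute, and so do the two annihilation parts.
For the mixed terms, we use $z'^\dagger(g)\Psi=(n+1)^{-1/2}\sum_{j=1}^{n+1}D_j\cdots D_n(\Psi\otimes g)$ and its mirror image.
All terms cancel except those in which the created particle is annihilated.
Thus $\phi(f)(1\otimes\phi'(g))-\phi'(g)(\phi(f)\otimes1)$ acts on $XF^{[n]}X$ as the multiplication by
\[
 \int f(\theta+i\pi)g(\theta)\Lambda(\theta)\,d\theta-\int f(\theta)g(\theta-i\pi)\Lambda'(\theta)\,d\theta,
\]
where
\begin{align*}
 \Lambda(\theta)&=(r^*\otimes1)\bigl(1_X\otimes S_1(\theta_1-\theta)\cdots S_n(\theta_n-\theta)\bigr),\\
 \Lambda'(\theta)&=(1\otimes r^*)\bigl(S_n(\theta-\theta_n)\cdots S_1(\theta-\theta_1)\otimes1_X\bigr).
\end{align*}
Applying \eqref{eq:crossing} $n$ times gives $\Lambda(\theta-i\pi)=\Lambda'(\theta)$.
On the strip $-\pi<\operatorname{Im}\theta<0$, the function $\Lambda$ is bounded and analytic, while $f(\cdot+i\pi)$ and $g$ are in the Hardy space.
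Shifting the contour shows that the two integrals agree.
\end{proof}

The fields are bounded by a multiple of $\sqrt{n+1}$ on $n$ particles.
Hence the vectors of finite particle number are entire analytic for the symmetric operators
$\phi(f)+\phi(f)^*$ on $(\one\oplus X)F$ and $\phi'(g)+\phi'(g)^*$ on $F(\one\oplus X)$.
By Lemma \ref{lm:commute} and \eqref{eq:adjoint}, the unitary groups generated by these left and right operators commute.
We define $\bR$ as the commutant of all the left unitary groups, and $\bL$ as the commutant of $\bR$.
Then $\bR$ is the commutant of $\bL$ and contains the right unitary groups.
On vectors of finite particle number, the elements of $\bR$ commute with $\phi(f)$, and those of $\bL$ with $\phi'(g)$.

The space $\Dom e^{-\pi p}$ is preserved by the boosts and by the translations in $\overline{W_L}$. This gives (W2).
The subobject generated by $\bR$ from $\Omega$ reduces the right unitary groups, so it contains all products of right fields applied to $\Omega$.
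These are total, by induction on the particle number. The same holds for $\bL$, which gives (W3).

\subsection{The modular structure}
The next lemma is a categorical form of the Bisognano--Wichmann property of \cite{BL04,AL17,CL23}.
The space $\Hom(Z,FZ)$ carries the scalar product given by $\tr_Z$, and its elements are sequences of functions with values in $\Hom(Z,X^nZ)$.

\begin{lemma}\label{lm:BW}
Property {\rm(W4)} holds. The modular conjugation has the form
$(J\Psi)_n(\theta_1,\dots,\theta_n)=j_n\Psi_n(\theta_n,\dots,\theta_1)$ with an antiunitary $j_n$ on $\Hom(Z,X^nZ)$.
\end{lemma}
\begin{proof}
Call \emph{polynomial} a linear combination of products of morphisms $1_F\otimes k$, with $k$ in $\cB$, and of operators $\phi'(h)\otimes1$,
where $h$ has a compactly supported Fourier transform.
For a polynomial $b$ and $w\in\bbC$, let $b_w$ be obtained by replacing each $h$ with $e^{wp}h$.
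Then $b_w\Omega=e^{wP}b\Omega$ and $(b_w)^*=(b^*)_{-\bar w}$.

Let $b:FZ'\to FZ$ be a polynomial, and let $B:FZ\to FZ'$ be a product of polynomials and of at most one element of $\bR$. We claim that
\begin{equation}\label{eq:KMS}
 \Tr_{Z'}(\Omega^*Bb\,\Omega)=\Tr_Z(\Omega^*b_{-2\pi}B\,\Omega).
\end{equation}
The factors of $b$ can be moved one at a time, so it suffices to take $b=(\phi'(h)\otimes1)(1\otimes k)$ with $k:Z'\to XZ$.
Put $k'=\int h(\theta+i\pi)(B\Omega)_1(\theta)\,d\theta\in\Hom(Z,XZ')$.
We have $\phi'(h)\Omega=\phi(h)\Omega$, and $\phi(h)$ commutes with $B$.
Hence $\Omega^*Bb\,\Omega=(r^*\otimes1)(1\otimes k')k$.
Directly from the definition, $\Omega^*b_{-2\pi}B\,\Omega=(r^*\otimes1)(1\otimes k)k'$.
The two traces agree by sphericality.

Let $b:FZ\to FZ$ be a polynomial. By \eqref{eq:KMS}, $\|b^*\Omega\|=\|e^{\pi P}b\Omega\|$.
Thus $Je^{\pi P}b\Omega=b^*\Omega$ defines an antiunitary involution with $JPJ=-P$.
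It preserves the filtration by the degree of polynomials, hence the particle number.
Comparing the top components of $b\Omega$ and $b^*\Omega$ by \eqref{eq:adjoint}, we find $J\Pi_n=\Pi_n\tilde J$.
Here $\tilde J$ is given by the formula in the statement, with $j_nk=(1\otimes k^*)(r_n\otimes1)$ and $r_n:\one\to X^{2n}$ the nested product of $n$ copies of $r$.
Since $J$ and $\tilde J$ are both antiunitary, $\tilde J$ commutes with $\Pi_n$ and restricts to $J$.

For $s\in\bR(Z,Z)$, equation \eqref{eq:KMS} reads $\<Jb\Omega,Js^*\Omega\>=\<e^{\pi P}Jb\Omega,s\Omega\>$.
The vectors $Jb\Omega$ form a core for $e^{\pi P}$, so $e^{\pi P}s\Omega=Js^*\Omega$.
The dense subspace $\bR(Z,Z)\Omega$ is boost invariant, hence also a core. Thus $Je^{\pi P}$ is the Tomita operator.
\end{proof}

We have obtained a wedge datum, which we call the \textbf{kink model} of $(X,m)$.
The construction is symmetric under reversing the order of all tensor factors together with $\theta\mapsto-\theta$.
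The proofs of Lemma \ref{lm:BW} and of Lemma \ref{lm:bound} below use only that $\bR$ is covariant, satisfies (W3) and commutes with the left fields.
Hence both lemmas have mirror versions for $\bL$.

\subsection{Splitting}
On $L^2(\bbR^n)$ put $N_n=\exp\bigl(\frac{\pi}{4n}\sum_j|p_j|\bigr)$, with $N_0=1$.

\begin{lemma}\label{lm:bound}
There is a constant $C$, independent of $c$ and $n$, such that for $s\in\bR(c,\one)$ the vector
$\Phi(s)=e^{\pi P/2}U(0,\frac1m)s\Omega$ satisfies $\|N_n\Phi(s)_n\|^2\le C\sigma^n\|s\|^2$.
\end{lemma}
\begin{proof}
We regard $s$ as an element of $\bR(Z,Z)$ with $Z=\one\oplus c$, which changes the norms of vectors by a factor at most $\sqrt2$.
We prove the bound for all $s\in\bR(Z,Z)$ with $\|s\|\le1$ and all $n\ge1$.
On $\Hom(Z,FZ)$ the Hilbert norm is at most the operator norm.

Let $\chi=s\Omega$. We have $(\phi(f)\otimes1)(1_X\otimes\chi)=s(\phi(f)\Omega\otimes1)$.
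The component with $n-1$ particles gives
$\|(z(e^{-\pi p}f)\otimes1)(1\otimes\chi_n)\|\le(1+\sqrt{n-1})\|f\|$.
After bending the factor $X$,
\[
 \Bigl\|\int(e^{-\pi p}f)(\theta)\,\chi_n(\theta,\cdot)\,d\theta\Bigr\|\le2\sqrt\delta\,\|f\| .
\]
View $\chi_n$ as a Hilbert--Schmidt operator $\hat\chi$ into the space $L^2(\bbR)$ of its first variable.
The last inequality shows that its range lies in $\Dom e^{\pi p}$, and that $\|(1+e^{\pi p})\hat\chi\|\le3\sqrt\delta$ in operator norm. Now
\[
 e^{\pi p/2}e^{-i\sinh\theta}\hat\chi=\Bigl[e^{-\cosh\theta}\,\frac1{2\cosh(\pi p/2)}\Bigr](1+e^{\pi p})\hat\chi ,
\]
and the operator in brackets is Hilbert--Schmidt.
Therefore $\Psi=U(0,\frac1m)\chi_n$ satisfies $\|e^{\pi p_1/2}\Psi\|\le C_1$, where $C_1$ depends only on $\delta$.
By the symmetry of $\Psi$,
\[
 \Psi(\theta_1,\dots,\theta_n)=S_{j-1}(\theta_j-\theta_{j-1})\cdots S_1(\theta_j-\theta_1)\,
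 \Psi(\theta_j,\theta_1,\dots,\theta_{j-1},\theta_{j+1},\dots,\theta_n),
\]
so $\|e^{\pi p_j/2}\Psi\|\le C_1\sigma^n$ for all $j$.
The same bound holds for the vector built from $s^*$, which is $Je^{\pi P}\Psi$.
By the form of $J$, it becomes $\|e^{\pi P-\pi p_j/2}\Psi\|\le C_1\sigma^n$.
Since $\|\Psi\|\le1$ and $\|e^{\pi P}\Psi\|\le1$, the Cauchy--Schwarz inequality gives
\[
 \|e^{\pm\pi p_j/4}e^{\pi P/2}\Psi\|^2\le C_1\sigma^n .
\]
Finally, $N_n^2\le\frac1n\sum_j(e^{\pi p_j/2}+e^{-\pi p_j/2})$ by convexity.
\end{proof}

\begin{theorem}\label{th:kink}
Let $O$ be a double cone and $\epsilon>0$. If $m$ is large enough, the kink model of $(X,m)$ is split at $O$
by a unitary $V$ with $\|V(\Omega\otimes\Omega)-\Omega\|<\epsilon$.
\end{theorem}
\begin{proof}
Changing $m$ only rescales the translations. Thus we may take $m=1$ and prove the claim for some sufficiently large $O$.
If $c$ occurs in no power of $X$, then $\bL(c,\one)=\bR(c,\one)=0$.
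We may therefore replace $\cB$ with the subcategory generated by $X$.
Then the datum is full, because $\Hom(c,F^{[n]})\cong L^2(\{\theta_1<\dots<\theta_n\})\otimes\Hom(c,X^n)$.

\emph{Step 1: a Hilbert--Schmidt estimate.}
For $\tau\ge1$ let $b_n=e^{-\tau\cosh\theta}e^{-\pi|p|/4n}$, and define
\[
 T_c=\bigoplus_n(2\sigma)^{n/2}\,\Pi_n(b_n^{\otimes n}\otimes1)\ :\ \bigoplus_nL^2(\bbR^n)\otimes\Hom(c,X^n)\to\cH_c .
\]
The integral kernel of $b_n$ is positive, and the $D_j$ are permutations followed by unitary multipliers.
Hence the kernel of $\Pi_n(b_n^{\otimes n}\otimes1)$ is bounded pointwise in norm by that of $\Pi_n^+b_n^{\otimes n}$,
where $\Pi_n^+$ is the Bose symmetrizer.
We have $\|b_nb_n^*\|\le e^{-2\tau}$ and $\Tr b_nb_n^*\le ne^{-2\tau}$. With $\kappa=e^{2\tau}/2$ it follows that
\[
 \|\Pi_n^+b_n^{\otimes n}\|_2^2\le\kappa^{-n}\det(1-\kappa b_nb_n^*)^{-1}\le\kappa^{-n}e^{2\kappa\Tr b_nb_n^*}\le(2e^{1-2\tau})^n .
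\]
Since $\sum_cd(c)^2\dim\Hom(c,X^n)\le\delta^{2n}$, we can fix $\tau$ so large that
\begin{equation}\label{eq:HS}
 \sum_cd(c)^2\|T_c\|_2^2\le\sum_n(4\sigma\delta^2e^{1-2\tau})^n<\infty .
\end{equation}

\emph{Step 2: the vacuum pairing is a sum of products.}
Let $y=-x=(0,\tau+1)$ and $O=(x,y)$.
For $s\in\bR_y(c,\one)$ let $s_0\in\bR(c,\one)$ be its translate, and put $\beta(s)=\bigoplus_n(2\sigma)^{-n/2}N_n\Phi(s_0)_n$.
By Lemma \ref{lm:bound}, $\beta$ is bounded uniformly in $c$.
The functional $\<\xi,\beta(\cdot)\>$ is normal if $\xi$ has finite particle number and a compactly supported Fourier transform, hence for all $\xi$.
Under the shift $\theta_j\mapsto\theta_j-\frac{i\pi}2$, the multiplier $U(0,\tau)$ becomes $\prod_je^{-\tau\cosh\theta_j}$.
Thus $e^{\pi P/2}s\Omega=T_c\beta(s)$.
In the same way $e^{-\pi P/2}t\Omega=T_c\beta'(t)$ for $t\in\bL_x(c,\one)$. Diagonalizing $T_c^*T_c$, we obtain
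\begin{equation}\label{eq:nuclear}
 \<t\Omega,s\Omega\>=\<\beta'(t),T_c^*T_c\beta(s)\>=\sum_i\overline{\mu_{c,i}(t)}\,\nu_{c,i}(s)
\end{equation}
with normal functionals. By \eqref{eq:HS}, $\sum_{c,i}d(c)^2\|\mu_{c,i}\|\,\|\nu_{c,i}\|<\infty$.

\emph{Step 3: each product is a coefficient of $FF$.}
Fix $\mu=\mu_{c,i}$, $\nu=\nu_{c,i}$ and $d=d(c)$.
By Proposition \ref{pr:full}(2), and because $\cL_x$ and $\cR_y$ are in standard form on $\cH_\one$, we can write
\[
 \mu(t)=\<\alpha',t\alpha\>,\qquad \nu(s)=\<\gamma,(s\otimes1)(\gamma'\otimes\bar R_c)\>
\]
with $\alpha\in(cF)_\one$, $\gamma\in(F\bar c)_\one$ and $\alpha',\gamma'\in\cH_\one$.
Here $\|\alpha\|\|\alpha'\|=\|\mu\|$ and $\|\gamma\|\|\gamma'\|\le d^{1/2}\|\nu\|$.
Define $\xi_1:\bar c\to F$ and $\xi_2:c\to F$ by $(1\otimes\xi_1)\bar R_c=d\alpha$ and $(\xi_2\otimes1)\bar R_c=d\gamma$. Then
\[
 \alpha'^*t(1\otimes\xi_1)=\mu(t)\bar R_c^*,\qquad \xi_2^*s(\gamma'\otimes1)=\nu(s)1_c .
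\]
The vectors $\xi=(\xi_1\otimes\xi_2)R_c$ and $\xi'=\alpha'\otimes\gamma'$ in $(FF)_\one$ satisfy $\|\xi\|\|\xi'\|\le d^2\|\mu\|\|\nu\|$.
For $t\in\bL_x(c_1,\one)$ and $s\in\bR_y(c_2,\one)$, the morphism $(t\xi)^*(s\xi')$ equals $\overline{\mu(t)}\nu(s)1_c$ if $c_1=c_2=c$, and vanishes otherwise.

\emph{Step 4: conclusion.}
We rescale each pair $\xi,\xi'$ so that the two norms are equal, and take the direct sum over $(c,i)$.
This gives a countable direct sum $G$ of copies of $FF$, and $\xi,\xi'\in G_\one$ with $(t\xi)^*(s\xi')=(t\Omega)^*(s\Omega)$ for all $t,s$, by \eqref{eq:nuclear}.
Let $\Gamma\subset G\oplus F$ be the submodule generated by $\xi'\oplus\Omega$.
By bending, the last identity says that $\Gamma$ is orthogonal to $\xi\oplus(-\Omega)$.
So the submodule $\Gamma\cap F$ is orthogonal to the generator $\Omega$, and it vanishes.
Thus the projection $\Gamma\to G$ is injective, while the projection $\Gamma\to F$ has dense range.
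By polar decomposition, $F$ is isomorphic to a submodule of $G$.
By Lemma \ref{lm:factor}, all non-zero projections in $\End_O(G)$ are equivalent. Hence there is a module unitary $V:FF\to F$.

By Proposition \ref{pr:split}(1), $\frA$ is now irreducible on $\cH_\one$.
The Kaplansky density theorem gives $\tilde O\supset O$ and a unitary $w\in\cA(\tilde O)$ with $\|wV(\Omega\otimes\Omega)-\Omega\|<\epsilon$.
The unitary $wV$ splits the datum at $\tilde O$.
\end{proof}

\section{Construction of the net}\label{sec:net}

\subsection{Braided products}
Let $(F^i)_{i\in I}$ be wedge data indexed by a countable totally ordered set.
We assume that each $\bR^i$ is the commutant of $\bL^i$. This holds for kink models and for full data.
Let $F$ be the ordered tensor product of the $F^i$, that is, the inductive limit of the finite products along the vacua.
It carries the product vacuum and the product representation $U$.
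Write $F=F^{<i}F^iF^{>i}$. We let $t\in\bL^i(Y,Y')$ and $s\in\bR^i(Z,Z')$ act on $F$ by
\begin{align*}
 t^{(i)}&=(\ve(Y',F^{<i})^*\otimes1)\,(1\otimes t\otimes1)\,(\ve(Y,F^{<i})\otimes1),\\
 s^{(i)}&=(1\otimes\ve(F^{>i},Z')^*)\,(1\otimes s\otimes1)\,(1\otimes\ve(F^{>i},Z)).
\end{align*}
The \textbf{braided product} is $F$ with the systems $\bL,\bR$ generated by these morphisms.
By the hexagon identities, it is unchanged if consecutive factors are grouped together.

\begin{lemma}\label{lm:product}
The braided product is a wedge datum.
If each $F^i$ is split at $O$ by $V_i$, with $\sum_i\|V_i(\Omega\otimes\Omega)-\Omega\|<\infty$, then $F$ is split at $O$.
\end{lemma}
\begin{proof}
By grouping, it is enough to check commutativity for two factors.
The pairs $(t^{(i)},s^{(j)})$ with $i\le j$ commute directly from the definition.
Let $\kappa=\ve(F^2,F^1):F^2F^1\to F^1F^2$. Naturality and the hexagon identities give
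\begin{equation}\label{eq:flip}
 t^{(2)}=(1\otimes\kappa)(t\otimes1_{F^1})(1\otimes\kappa)^*,\qquad
 s^{(1)}=(\kappa\otimes1)(1_{F^2}\otimes s)(\kappa\otimes1)^* ,
\end{equation}
so $t^{(2)}$ and $s^{(1)}$ commute as well.

Properties (W1) and (W2) are clear. Property (W3) follows from $t^{(1)}(1\otimes t'^{(2)})\Omega=t\Omega\otimes t'\Omega$,
from its mirror image, and from the density of the finite products.
For (W4), let $\iota_i:F^i\to F$ insert the vacua of the other factors. It intertwines the actions of $\bL^i$ and $\bR^i$.
For $s\in\bR$, the compression $\iota_i^*s\iota_i$ therefore commutes with $\bL^i$ and belongs to $\bR^i$.
For $b\in\bR^i$ we have
\[
 \Omega^*sb^{(i)}\Omega=\Omega^*(\iota_i^*s\iota_i)b\,\Omega,\qquad \Omega^*b^{(i)}s\,\Omega=\Omega^*b(\iota_i^*s\iota_i)\Omega .
\]
Suppose that $b$ is entire analytic for the boosts, and put $b_w=e^{wP}be^{-wP}$.
By (W4) for $F^i$ and the object $Z\oplus Z'$, the KMS identity \eqref{eq:KMS} holds for $s$ and $b^{(i)}$.
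It then holds for products of such elements $b^{(i)}$.
Their span is a dense boost invariant $*$-subalgebra of $\bR(Z,Z)$, which proves (W4).

For two factors, \eqref{eq:flip} and naturality show that $(V_1\otimes V_2)(1\otimes\kappa\otimes1)$
is a module unitary $F^1F^2F^1F^2\to F^1F^2$. This can be iterated for finitely many factors.
The braidings act trivially on the vacua.
By the summability condition, these unitaries and their adjoints converge on the inductive limit.
\end{proof}

\subsection{The net \texorpdfstring{$\cA_\cB$}{} and Haag duality}
Enumerate the simple objects of $\cB$. For $n\ge1$, choose $X_n$ as in Section \ref{sec:kink} containing the first $n$ of them
(all of them, if there are fewer).
Let $O_n$ be the double cone with corners $(0,\pm\frac1{2n})$.
By Theorem \ref{th:kink}, there is a kink model $K_n$ of $X_n$ which is split at $O_n$, with $\|V_n(\Omega\otimes\Omega)-\Omega\|<2^{-n}$.
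We form the braided products
\[
 G_n=\cdots K_{n+2}K_{n+1}K_n,\qquad G=G_1,\qquad F_N=G^N,\qquad F=GGG\cdots .
\]
All of them are full. By Lemma \ref{lm:product}, $G_n$ is split at $O_n$, and every $F_N$ is split at $O_1$.
We define $\cA_\cB$ as the net $\cA$ of the datum $F$, acting on $\cH_\one$. From now on, symbols without further labels refer to $F$.

Let $\iota_N:F_N\to F$ insert the remaining vacua, and put $E_N(T)=\iota_N^*T\iota_N\otimes1$ for $T\in\End(F)$.
We identify $\End(F_N)$ with $\End(F_N)\otimes1$.
Then $E_N$ maps $\cL_x$, $\cR_x$ and $\cA(O)$ onto their subalgebras associated with $F_N$, by Proposition \ref{pr:full}(2).
If $T$ lies in a wedge algebra, then $E_N(T)\Omega=\iota_N\iota_N^*T\Omega\to T\Omega$. As $\Omega$ is separating,
\begin{equation}\label{eq:EN}
 E_N(T)\to T\quad\text{strongly}.
\end{equation}

\begin{theorem}\label{th:net}
The triple $(\cA_\cB,U,\Omega)$ is a local net with a mass gap.
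It has the Bisognano--Wichmann property and satisfies Haag duality for all double cones.
Every $\cA_\cB(O)$ contains a type III factor, and $\Omega$ is cyclic for $\cA_\cB(O)$ if the width of $O$ exceeds $2$.
\end{theorem}
\begin{proof}
By Proposition \ref{pr:split}(2) for each $F_N$, the vacuum is cyclic for the double cones of width greater than $2$.
Together with (W1), this gives (N4), (N5) and the mass gap.
By Proposition \ref{pr:split}(1) and \eqref{eq:EN}, the local algebras in the wedges generate $\cL_x$ and $\cR_x$.
Hence the Bisognano--Wichmann property follows from (W4), and
\begin{equation}\label{eq:irreducible}
 \frA''=\End(F)
\end{equation}
follows from Proposition \ref{pr:full}(3).
Given $O$, the first factor $G_n$ of $F$ is split at $O$ for large $n$.
Its local algebra is contained in $\cA(O)$ and is a type III factor by Lemma \ref{lm:factor}.

Let us prove Haag duality for $O=(x,y)$.
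By Proposition \ref{pr:full}(1), an operator on $\cH_\one$ which commutes with $\frA(O')$
is the restriction of some $T\in\cR_x$ commuting with $\cR_y$.
We have to show that $T$ commutes with the whole system $\bR_y$.

Fix $c$ and a unitary $v\in\bR^G_y(c,\one)$ of the datum $G$. Let $v^{(k)}$ be its action through the $k$-th factor of $F$.
Since $v^{(k)}v^{(1)*}\in\cR_y$ commutes with $T$, the element
\[
 \tilde T=v^{(k)*}\,T\,v^{(k)}\in\bR_x(c,c)
\]
does not depend on $k$.
Given $\epsilon>0$, choose $t\in\bL^G_x(c,\one)$ with $\|t\Omega-v\Omega\|<\epsilon$.
Then $\|t^{(k)}\Omega-v^{(k)}\Omega\|<\epsilon$ for all $k$, because the factors are identical.
Every $B\in\cR_x$ commutes with $t^{(k)}$, so
\[
 \|Bv^{(k)}\Omega\|\le\epsilon\|B\|+\|t\|\,\|B\Omega\| .
\]
We apply this to $B=T-E_N(T)$ with $k>N$. As $E_N(T)$ commutes with $v^{(k)}$, we obtain
\[
 \|(\tilde T-T\otimes1)\Omega\|=\|Bv^{(k)}\Omega-v^{(k)}(B\Omega\otimes1)\|\le2\epsilon\|T\|+(1+\|t\|)\,\|B\Omega\| .
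\]
Let first $N\to\infty$ and then $\epsilon\to0$. Since $\Omega$ is separating, $\tilde T=T\otimes1$.
Thus $T$ commutes with $v^{(1)}$, hence with $\bR_y(c,\one)=\cR_yv^{(1)}$.
As $c$ is arbitrary, $T\in\cR_x\cap\cL_y=\cA(O)$.
\end{proof}

\section{Classification of the DHR representations}\label{sec:class}

\subsection{Charge-shifting unitaries}
Let $Y\in\hB$. We make $YF$ an $O$-module by treating $Y$ as an additional first factor of the braided product.
That is, $s$ acts as $1_Y\otimes s$, and $t\in\bL_x(Y_1,Y_2)$ acts as
\[
 (\ve(Y_2,Y)^*\otimes1)(1_Y\otimes t)(\ve(Y_1,Y)\otimes1).
\]

\begin{lemma}\label{lm:shift}
For every $Y\in\hB$ and every double cone $O$, there is a unitary $O$-module map $\psi:YF\to F$.
\end{lemma}
\begin{proof}
Write $F=KF'$, where $K=G_n$ is split at $O=(x,y)$.
There is a unitary $v:KY\to K$ which commutes with $\bL^K_x$.
For $Y\in\cB$ this is Proposition \ref{pr:full}(2).
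For an infinite direct sum, we combine the unitaries of the summands by isometries in $\cR^K_x$ whose ranges sum to $1$.
We obtain a chain of module unitaries
\[
 YK\xrightarrow{\,1\otimes V^*\,}YKK\xrightarrow{\,\ve(K,Y)^*\otimes1\,}KYK\xrightarrow{\,v\otimes1\,}KK\xrightarrow{\,V\,}K .
\]
On $KYK$ the systems act on the outer factors, and the second arrow is a module map by \eqref{eq:flip}.
Tensoring the composite with $1_{F'}$ gives $\psi$. It intertwines the systems of both $K$ and $F'$ by naturality of $\ve$.
\end{proof}

For such a pair $(Y,\psi)$ we put
\[
 \rho_\psi(T)=\psi(1_Y\otimes T)\psi^*,\qquad T\in\frA .
\]
If $\tilde O\supset O$ and $T\in\cA(\tilde O)$, then $1_Y\otimes T$ is an $\tilde O$-module map, so $\rho_\psi(T)\in\cA(\tilde O)$.
If $T$ lies in $\cL_x$ or in $\cR_y$, then it acts on the module $YF$ as $1_Y\otimes T$, so $\rho_\psi(T)=T$.
Thus $\rho_\psi$ is an endomorphism of $\frA$ localized in $O$.
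As a representation it is equivalent, through $\psi$, to the representation on
\begin{equation}\label{eq:sectors}
 (YF)_\one\cong\bigoplus_c\Hom(\bar c,Y)\otimes\cH_c .
\end{equation}
This is covariant under $1\otimes U$ with positive energy. Hence $\rho_\psi\in\DHR(\cA_\cB)$.

\subsection{The equivalence}
\begin{lemma}\label{lm:complete}
Every positive-energy DHR representation $\pi$ of $\cA_\cB$ is a direct sum of copies of the representations $\cH_c$.
\end{lemma}
\begin{proof}
By translation covariance, $\pi$ is equivalent to the vacuum representation on every wedge.
By Proposition \ref{pr:split}(3), its restriction to the net of $F_N$ extends to a normal representation $\pi_N$ of $\End(F_N)$.
The $\pi_N$ are compatible with each other, by normality.

Let $U_N$ and $U_\pi$ be the translations of $F_N$ and of $\pi$, with Hamiltonians $H_N$ and $H_\pi$.
The space of $\pi$ decomposes under $\pi_N$ as $\bigoplus_c(F_N)_c\otimes\cK_c$.
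The operator $U_\pi(x)\pi_N(U_N(x))^*$ commutes with the range of $\pi_N$, so $U_\pi=\bigoplus_cU_N\otimes U'_c$.
By boost covariance, each of the two positive lightlike generators of $U_N$ has $0$ in its spectrum on $(F_N)_c$.
Since those of $U_\pi$ are positive, so are those of $U_c'$. Hence $H_\pi\ge\pi_N(H_N)$ as quadratic forms.

Let $q_k$ be the image under $\pi_N$, $N\ge k$, of the vacuum projection of the $k$-th factor $G$.
By the mass gap, $H_\pi\ge\sum_{k\le N}(1-q_k)$ for all $N$.
Therefore the projections $Q_N=\prod_{k>N}q_k$ increase to $1$.
Let $\xi$ be in the range of $Q_N$ and let $T$ be local. By \eqref{eq:EN} and local normality,
\[
 \<\xi,\pi(T)\xi\>=\lim_{N'\to\infty}\<\xi,\pi_{N'}(E_{N'}(T))\xi\>=\<\xi,\pi_N(E_N(T))\xi\> ,
\]
which is normal in $T$. Such vectors $\xi$ are dense, so $\pi$ extends normally to $\frA''=\prod_cB(\cH_c)$.
\end{proof}

\begin{theorem}\label{th:classification}
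There is a unitary braided tensor equivalence $\hB\simeq\DHR(\cA_\cB)$.
It identifies $\cB$ with the subcategory of objects with finite statistics.
Every object of $\DHR(\cA_\cB)$ is Poincar\'e covariant and can be localized in any double cone.
\end{theorem}
\begin{proof}
Consider the category of pairs $(Y,\psi)$, where $\psi:YF\to F$ is a module unitary for some double cone, with the morphisms of $\hB$.
It is a strict tensor category with $(Y,\psi)(Y',\psi')=(YY',\psi(1\otimes\psi'))$; the hexagon identity shows that this is again such a pair.
By Lemma \ref{lm:shift} it is equivalent to $\hB$. We define a $*$-functor by
\[
 (Y,\psi)\mapsto\rho_\psi,\qquad \Hom(Y,Y')\ni f\mapsto\psi'(f\otimes1_F)\psi^* .
\]
It is a strict tensor functor by direct substitution.
By \eqref{eq:irreducible}, the $\cH_c$ are irreducible and mutually inequivalent representations of $\frA$.
Thus \eqref{eq:sectors} shows that the functor is fully faithful.
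It is essentially surjective by Lemma \ref{lm:complete}.

It remains to compare the braidings. By naturality and Lemma \ref{lm:shift}, we may assume that
$\psi$ and $\psi'$ belong to double cones $(x,y)$ and $(x',y')$ with $y\le x'$, and that $Y\in\cB$.
As $\psi$ commutes with $\bR_y$, it lies in $\bL_y(Y,\one)\subset\bL_{x'}(Y,\one)$.
As $\psi'$ intertwines the actions of $\bL_{x'}$, we get the exchange relation
\[
 \psi(1_Y\otimes\psi')=\psi'(1_{Y'}\otimes\psi)(\ve(Y,Y')\otimes1_F).
\]
It says that the functor maps $\ve(Y,Y')$ to the identity when $\rho_\psi$ is localized to the left of $\rho_{\psi'}$.
This property characterizes the DHR braiding.
Finally, the objects of $\hB$ which have a conjugate are exactly those of $\cB$.
\end{proof}

\begin{example}
Every unitary modular tensor category is of the form covered by Theorem \ref{th:classification}, whatever its Witt class.
This includes the Drinfeld center of every unitary fusion category, hence the double of every finite index, finite depth subfactor,
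such as the extended Haagerup subfactor.
Infinite and degenerate categories are allowed as well.
For instance, one can take the category with simple objects $n\in\bbZ$ and braiding $e^{i\pi\lambda nn'}$, for any real $\lambda$.
\end{example}

\begin{remark}
By \cite{Mug98}, a Haag dual net with the split property for wedges has no non-trivial DHR sector.
Theorems \ref{th:net} and \ref{th:classification} show that a mass gap cannot replace the split property in that statement:
together with Haag duality, it puts no restriction on the braided category.
The infinite repetition of the factor $G$ is what makes Haag duality hold in our construction.
We do not know whether an arbitrary $\cB$ can be realized with the Reeh--Schlieder property for all double cones.
\end{remark}

{\small
\begin{thebibliography}{BKLR16}
\bibitem[AGT25]{AGT25} M.~S. Adamo, L.~Giorgetti and Y.~Tanimoto. Rational and non-rational two-dimensional conformal field theories arising from lattices. arXiv preprint, 2025.
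\bibitem[AL17]{AL17} S.~Alazzawi and G.~Lechner. Inverse scattering and local observable algebras in integrable quantum field theories. \emph{Comm. Math. Phys.} 354, 2017. arXiv:1608.02359.
\bibitem[Bax82]{Bax82} R.~J. Baxter. \emph{Exactly solved models in statistical mechanics}. Academic Press, 1982.
\bibitem[Bis16]{Bis16} M.~Bischoff. A remark on CFT realization of quantum doubles of subfactors: case index $<4$. \emph{Lett. Math. Phys.} 106, 2016.
\bibitem[BKLR16]{BKLR16} M.~Bischoff, Y.~Kawahigashi, R.~Longo and K.-H. Rehren. Phase boundaries in algebraic conformal QFT. \emph{Comm. Math. Phys.} 342, 2016.
\bibitem[BCL+25]{BCL25} M.~Blakeney, L.~Corcoran, M.~de~Leeuw, B.~Pozsgay and E.~Vernier. Temperley-Lieb integrable models and fusion categories. arXiv:2510.19902.
\bibitem[BL04]{BL04} D.~Buchholz and G.~Lechner. Modular nuclearity and localization. \emph{Ann. Henri Poincar\'e} 5, 2004.
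\bibitem[BJ26]{BJ26} I.~Bunner and C.~Jones. Universal fusion category symmetries on tensor products of infinite-dimensional Hilbert spaces. arXiv:2605.21327.
\bibitem[CCK24]{CCK24} C.~Copetti, L.~C\'ordova and S.~Komatsu. S-matrix bootstrap and non-invertible symmetries. arXiv:2408.13132.
\bibitem[CL23]{CL23} R.~Correa da Silva and G.~Lechner. Modular structure and inclusions of twisted Araki-Woods algebras. \emph{Comm. Math. Phys.} 402, 2023.
\bibitem[DX06]{DX06} C.~Dong and F.~Xu. Conformal nets associated with lattices and their orbifolds. \emph{Adv. Math.} 206, 2006.
\bibitem[DHR]{DHR} S.~Doplicher, R.~Haag and J.~E. Roberts. Local observables and particle statistics I, II. \emph{Comm. Math. Phys.} 23, 1971, and 35, 1974.
\bibitem[DP02]{DP02} S.~Doplicher and G.~Piacitelli. Any compact group is a gauge group. \emph{Rev. Math. Phys.} 14, 2002.
\bibitem[DR90]{DR90} S.~Doplicher and J.~E. Roberts. Why there is a field algebra with a compact gauge group describing the superselection structure in particle physics. \emph{Comm. Math. Phys.} 131, 1990.
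\bibitem[EW07]{EW07} J.~Erlijman and H.~Wenzl. Subfactors from braided $C^*$ tensor categories. \emph{Pacific J. Math.} 231, 2007.
\bibitem[EG22]{EG22} D.~E. Evans and T.~Gannon. Reconstruction and local extensions for twisted group doubles, and permutation orbifolds. \emph{Trans. Amer. Math. Soc.} 375, 2022.
\bibitem[FRS89]{FRS89} K.~Fredenhagen, K.-H. Rehren and B.~Schroer. Superselection sectors with braid group statistics and exchange algebras I. \emph{Comm. Math. Phys.} 125, 1989.
\bibitem[GR26]{GR26} T.~Gannon and B.~C. Rayhaun. Hypergroup symmetry in relative quantum field theories and chiral algebras. arXiv:2606.05279.
\bibitem[Hua26]{Hua26} T.-C. Huang. Haagerup conformal field theory at central charge eight. arXiv:2610.14441.
\bibitem[Jon24]{Jon24} C.~Jones. DHR bimodules of quasi-local algebras and symmetric quantum cellular automata. \emph{Quantum Topol.} 15, 2024.
\bibitem[Jon17]{Jon17} V.~F.~R. Jones. Some unitary representations of Thompson's groups $F$ and $T$. \emph{J. Comb. Algebra} 1, 2017.
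\bibitem[Kaw18]{Kaw18} Y.~Kawahigashi. Conformal field theory, vertex operator algebras and operator algebras. \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.
\bibitem[Lec08]{Lec08} G.~Lechner. Construction of quantum field theories with factorizing S-matrices. \emph{Comm. Math. Phys.} 277, 2008.
\bibitem[LS14]{LS14} G.~Lechner and C.~Sch\"utzenhofer. Towards an operator-algebraic construction of integrable global gauge theories. \emph{Ann. Henri Poincar\'e} 15, 2014.
\bibitem[LRS03]{LRS03} A.~LeClair, J.~M. Rom\'an and G.~Sierra. Russian doll renormalization group and Kosterlitz--Thouless flows. \emph{Nuclear Phys. B} 675, 2003.
\bibitem[Lon79]{Lon79} R.~Longo. Notes on algebraic invariants for non-commutative dynamical systems. \emph{Comm. Math. Phys.} 69, 1979.
\bibitem[LR97]{LR97} R.~Longo and J.~E. Roberts. A theory of dimension. \emph{$K$-Theory} 11, 1997.
\bibitem[M\"ug98]{Mug98} M.~M\"uger. Superselection structure of massive quantum field theories in $1+1$ dimensions. \emph{Rev. Math. Phys.} 10, 1998.
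\bibitem[NY16]{NY16} S.~Neshveyev and M.~Yamashita. Drinfeld center and representation theory for monoidal categories. \emph{Comm. Math. Phys.} 345, 2016.
\bibitem[Sch97]{Sch97} B.~Schroer. Modular localization and the bootstrap-formfactor program. \emph{Nuclear Phys. B} 499, 1997.
\bibitem[Tak72]{Tak72} M.~Takesaki. Conditional expectations in von Neumann algebras. \emph{J. Funct. Anal.} 9, 1972.
\bibitem[Tan14]{Tan14} Y.~Tanimoto. Construction of two-dimensional quantum field models through Longo-Witten endomorphisms. \emph{Forum Math. Sigma} 2, 2014.
\bibitem[Tom59]{Tom59} J.~Tomiyama. On the projection of norm one in $W^*$-algebras III. \emph{T\^ohoku Math. J.} 11, 1959.
\bibitem[Was98]{Was98} A.~Wassermann. Operator algebras and conformal field theory III. \emph{Invent. Math.} 133, 1998.
\end{thebibliography}
}

\end{document}
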